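\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\ka}{K\"ahler}
\newcommand{\om}{\omega}
\newcommand{\ho}{\hat\omega}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\cC}{\mathcal C}
\newcommand{\tU}{\widetilde U}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Fundamental groups of log Calabi-Yau varieties]
{Simultaneous completion of K\"ahler metrics and fundamental groups of log Calabi-Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\pi_1(X_{\reg}\setminus D)$ is virtually nilpotent whenever $(X,D)$ is a log canonical pair with $D$ reduced and $-(K_X+D)$ nef. In particular the regular locus of a klt Calabi-Yau variety has virtually abelian fundamental group. The proof makes an incomplete \ka\ metric complete by one time step of the \ka-Ricci flow, with an error in the Ricci lower bound that stays bounded in $L^2$.
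\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Yau \cite{Yau} and Cheeger-Gromoll, a compact \ka\ manifold with $c_1=0$ has virtually abelian fundamental group. P\u{a}un \cite{Pa} extended this to nef anticanonical bundles, combining the short loops of Demailly-Peternell-Schneider \cite{DPS} with a Margulis lemma. Campana \cite{Ca} conjectured the same conclusion for all special manifolds, a class containing those of Kodaira dimension zero. In the noncompact case nilpotent groups must be allowed: removing the zero section from a line bundle of nonzero degree over an elliptic curve produces a Heisenberg group. Cadorel, Deng and Yamanoi \cite{CDY} conjectured that special quasi-projective manifolds have virtually nilpotent fundamental group, and proved this for its linear quotients.\\

The basic test case is the regular locus of a singular log Calabi-Yau variety. For klt varieties with $K_X\equiv0$, Greb, Guenancia and Kebekus \cite{GGK} controlled the finite dimensional representations of $\pi_1(X_{\reg})$, leaving open whether the group itself is virtually abelian. Braun \cite{Br} proved finiteness for klt weak Fano varieties. Gachet, Liu and Moraga \cite{GLM} settled the case of log canonical Calabi-Yau surface pairs, and Fu, Guo, Song and Wang \cite{FGSW} treated regular loci in dimension three through the theory of RCD spaces. The analytic difficulty is that the natural metric on $X_{\reg}$ is incomplete, so comparison geometry does not apply to its universal cover.\\

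The Ricci flow offers a way to remove incompleteness. Giesen and Topping \cite{GT} showed that any metric on a surface can be made complete at once by the flow. Ge, Lin and Shen \cite{GLS} carried this to \ka\ manifolds: they add a small multiple of a complete background metric, solve the resulting Monge-Amp\`ere flow, and obtain estimates independent of the multiple from the Omori-Yau maximum principle. See also Huang-Lee-Tam \cite{HLT}. They call such solutions simultaneously complete.\\

In this paper we apply this idea to the problem above. Throughout, $X$ is a connected normal compact \ka\ space of dimension $n$, for example a normal projective variety, and $\om_X$ is a \ka\ form on it. A $\mathbb Q$-line bundle is nef if for every $\delta>0$ it has a smooth metric with curvature at least $-\delta\om_X$. On a projective variety this is the usual notion.

\begin{theorem}\label{main}
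Let $D$ be a reduced divisor on $X$, possibly zero, such that $(X,D)$ is log canonical and $-(K_X+D)$ is nef. Then $\Gamma=\pi_1(X_{\reg}\setminus D)$ is virtually nilpotent. Moreover there are subgroups $H\subset\Gamma_1\subset\Gamma$, with $H$ finite and normal, such that $\Gamma_1/H$ is nilpotent and its step, its rank and the index $[\Gamma:\Gamma_1]$ are bounded in terms of $n$.
\end{theorem}

As far as we know, this was not available for $n\geq4$ even when $D=0$ and $K_X\equiv0$. Recall that a finite cover is quasi-\'etale if it is unramified in codimension one.

\begin{corollary}\label{cor-klt}
If $X$ is a projective klt variety with $K_X\equiv0$, then $\pi_1(X_{\reg})$ is virtually abelian. It is finite if $H^1(X',\mathcal O_{X'})=0$ for every quasi-\'etale cover $X'\to X$.
\end{corollary}

\begin{corollary}\label{cor-qp}
Let $B$ be a simple normal crossing divisor on a projective manifold $Y$ such that $K_Y+B$ has numerical dimension zero. Then $\pi_1(Y\setminus B)$ is virtually nilpotent.
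\end{corollary}

To prove Theorem \ref{main} we approximate an incomplete metric on $X_{\reg}\setminus D$ by complete metrics on the same manifold. Unlike metrics on a compact resolution, these lift to the universal cover that we want to study.

\begin{theorem}\label{main2}
Let $(X,D)$ be log canonical with $D$ reduced, and suppose that $K_X+D$ has a smooth metric with curvature at most $\om_X$. Then $U=X_{\reg}\setminus D$ carries a \ka\ metric $\om$ and complete \ka\ metrics $\om_j$ such that:
\begin{enumerate}
\item[(i)] $\Ric(\om)\geq-\om$, the volume of $\om$ is finite, and there is a smooth proper function $b\geq1$ on $U$ with $\tr_\om\ddb b\leq n$;
\item[(ii)] on each compact set the $\om_j$ are uniformly equivalent to $\om$ and converge to it in $L^2$;
\item[(iii)] $\Ric(\om_j)\geq-(1+\rho_j)\om_j$, where each $\rho_j\geq0$ is bounded and continuous,
\[
\sup_j\int_U\rho_j^2\,\om_j^n<\infty,\qquad\text{and}\qquad\rho_j\to0\ \text{ in }L^2_{\rm loc}(U).
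\]
\end{enumerate}
\end{theorem}

The manifold $U$ need not be pseudoconvex, so the construction of \cite{GLS} cannot be applied directly. We first move the class by an amount of order $t$ into the \ka\ cone of a resolution, and solve the equation of $\om$ again in that class. We then take one implicit time step of length $t$ of the simultaneously complete flow, as in the continuity equation of La Nave-Tian \cite{LT}. Both moves change the class only by exceptional divisors, so intersection numbers change by $O(t^2)$. This is exactly what is needed for the $L^2$ bound in (iii).

That integral Ricci bounds on approximating metrics give gradient estimates in the limit was observed by Sz\'ekelyhidi \cite{Sz} and developed in \cite{CCHSTT,GS}. There the approximations live on a compact resolution, and their existence is a hypothesis verified in special cases. We adapt this principle to infinite covers, deduce the Li-Yau inequality there, and conclude by a theorem of Breuillard-Green-Tao \cite{BGT}. We do not treat fractional boundaries, and we do not bound the order of $H$.

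\section{The Omori-Yau maximum principle and other basic tools}

In this section we collect the known results that we use. Let $Y$ be a compact \ka\ manifold, $B=\sum B_i$ a simple normal crossing divisor, and $U=Y\setminus B$. Choose defining sections $\sigma_i$ with norms $|\sigma_i|<e^{-1}$ and a smooth volume form $dV$ on $Y$. Put
\[
|\sigma|^2=\prod_i|\sigma_i|^2,\qquad dV_B=\frac{dV}{|\sigma|^2},\qquad L=-2\sum_i\log(-\log|\sigma_i|^2).
\]
Let $\kappa$ be a \ka\ form on $Y$. After multiplying the norms by small constants, $\om_P=\kappa+\ddb L$ is the Carlson-Griffiths metric on $U$. It is complete, has finite volume and has bounded curvature. We write $\cC$ for the space of smooth functions on $U$ that are bounded together with all their covariant derivatives with respect to $\om_P$. It contains $C^\infty(Y)$ and $|\sigma_i|^c$ for $c\geq0$. We have $\om_P^n=e^{L+F}dV_B$ with $F\in\cC$.

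For any other \ka\ form $\beta$ on $Y$, rescaling the norms gives a function $L_\beta\in L+\cC$ such that $\beta+\ddb L_\beta$ is equivalent to $\om_P$. For smooth closed $(1,1)$-forms $\beta_l$ on $Y$ and functions $\psi_l\in\mathbb RL+\cC$, Stokes' theorem on $(U,\om_P)$ gives
\begin{equation}\label{eq:stokes}
\int_U\bigwedge_{l=1}^n(\beta_l+\ddb\psi_l)=\int_Y\bigwedge_{l=1}^n\beta_l.
\end{equation}

\begin{proposition}[\cite{Om,CY}]\label{prop-max}
If $\psi\in C^\infty(U)$ is bounded below, there are points $z_l\in U$ with $\psi(z_l)\to\inf\psi$ and $\ddb\psi(z_l)\geq-\om_P/l$.
\end{proposition}

\begin{proposition}[\cite{CY,Ko}]\label{prop-CY}
Let $\beta$ be a \ka\ form on $Y$, let $\lambda>0$ and let $F\in\cC$. There is $\xi\in\cC$ such that $\beta+\ddb(L+\xi)$ is equivalent to $\om_P$ and
\[
(\beta+\ddb(L+\xi))^n=e^{\lambda\xi+F+L}\,dV_B.
\]
\end{proposition}

\begin{lemma}[Aubin-Yau \cite{Yau}]\label{lem-AY}
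There is a constant $C_0$, depending only on $\kappa$, such that every \ka\ metric $\om'$ on $U$ satisfies
\[
\Delta_{\om'}\log\tr_\kappa\om'\geq-\frac{\tr_\kappa\Ric(\om')}{\tr_\kappa\om'}-C_0\tr_{\om'}\kappa,
\qquad\text{where }\Delta_{\om'}=\tr_{\om'}\ddb.
\]
\end{lemma}

The last two results will convert heat kernel bounds into group theory. The first is a special case of \cite[Theorem 1.1]{Gr}, and the second is \cite[Corollary 11.2]{BGT}.

\begin{proposition}[Grigor'yan]\label{prop-gauss}
Let $p_s$ be the minimal heat kernel of a connected Riemannian manifold, not necessarily complete. If $p_s(x,x)$ and $p_s(y,y)$ are at most $As^{-N}$ for $0<s<2$, then $p_1(x,y)\leq C(N)Ae^{-d(x,y)^2/5}$.
\end{proposition}

\begin{proposition}[Breuillard-Green-Tao]\label{prop-BGT}
For every $M\geq1$ there is an integer $M'$ with the following property. Let $\Gamma$ be generated by a finite symmetric set $S\ni1$. Suppose a finite set $A\supset S^{M'}$ satisfies $|A\cdot A|\leq M|A|$. Then there are subgroups $H\subset\Gamma_1\subset\Gamma$, with $H$ finite and normal and $\Gamma_1/H$ nilpotent, such that the index of $\Gamma_1$ and the step and rank of $\Gamma_1/H$ are bounded in terms of $M$. In particular $\Gamma$ is virtually nilpotent.
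\end{proposition}

\section{Simultaneous completion on the regular locus}\label{sec3}

In this section we prove Theorem \ref{main2}. Take a projective log resolution $\pi:Y\to X$, obtained by blowing up centers of codimension at least two, which is an isomorphism over $U$. Then $U=Y\setminus B$, where the simple normal crossing divisor $B$ consists of the strict transform of $D$ and all exceptional divisors. Put $\theta=\pi^*\om_X$ and $V=\int_Y\theta^n$. There are Hermitian norms and coefficients $c_i\geq0$, zero unless $B_i$ is exceptional, such that
\[
f=\sum_ic_i\log|\sigma_i|^2\leq0,\qquad\kappa=\theta+\ddb f
\]
extends to a \ka\ form on $Y$.

The given metric on $K_X+D$ defines a smooth volume form $\mu$ on $U$ with
\[
\theta':=\theta+\Ric(\mu)\geq0,
\]
and $\theta'$ extends smoothly to $Y$. Since $(X,D)$ is log canonical, for a suitable $dV$ we can write
\[
\mu=e^h\,dV_B,\qquad h=\sum_ia_i\log|\sigma_i|^2,
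\]
where the log discrepancies $a_i$ are nonnegative. Since $D$ is reduced, $a_i=0$ unless $B_i$ is exceptional.

Fix $c>0$ so small that $f_1=f+c\log|\sigma|^2$ satisfies $\theta+\ddb f_1\geq\kappa/2$. Fix $\Lambda\geq1$ so large that $\frac\Lambda2\kappa-\ddb h\geq\kappa$. For small $t>0$ put
\[
\tau=\Lambda t,\qquad G=\tau f+h\leq0,\qquad\theta_\tau=(1-\tau)\theta+\tau\kappa=\theta+\tau\ddb f.
\]
The form $\theta_\tau$ is \ka\ on $Y$. In this section $C$ denotes constants independent of $t$ and of the parameter $\eta\in(0,1]$ below. In estimates on a compact set $K\subset U$ they may depend on $K$.

\subsection*{The initial metric}
Apply Proposition \ref{prop-CY} with $\beta=\theta_\tau$, $\lambda=1$ and $F=\log(e^G+\eta)$. We obtain $\xi_1\in\cC$ such that, with $\psi=L+\xi_1$ and $w=\tau f+\psi$, the metric $\ho=\theta_\tau+\ddb\psi=\theta+\ddb w$ is complete and
\begin{equation}\label{eq:hat}
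\ho^n=e^\psi(e^G+\eta)\,dV_B=(1+\eta e^{-G})\,e^w\mu.
\end{equation}

\begin{lemma}\label{lem-C0}
We have $f+L-C\leq w\leq\psi\leq C$. Moreover $\xi_1\geq-C_t$ with $C_t$ independent of $\eta$.
\end{lemma}

\begin{proof}
The function $\psi$ extends to a $C\kappa$-plurisubharmonic function on $Y$, and $\int_Ue^{\psi+G}dV_B\leq\int_Y\theta_\tau^n\leq C$. By Jensen's inequality its average over a fixed ball in $U$ is at most $C$. Since $\psi-\sup\psi$ is bounded in $L^1(Y)$, we get $\psi\leq C$.

The function $w-f-L=\xi_1-(1-\tau)f$ is bounded below, and $\ho=\om_P+\ddb(w-f-L)$. At the points $z_l$ of Proposition \ref{prop-max} we have $\ho\geq(1-1/l)\om_P$. As $\ho^n\leq2e^{\xi_1+L}dV_B$, this gives $\xi_1(z_l)\geq-C$ for $l\geq2$. Since $f\leq0$, it follows that $\inf(w-f-L)\geq-C$. The same argument for $\psi-L_{\theta_\tau}$, with $\theta_\tau+\ddb L_{\theta_\tau}$ in place of $\om_P$, gives the last assertion.
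\end{proof}

In particular
\begin{equation}\label{eq:barrier}
w-f_1\geq-\frac c2\log|\sigma|^2-C.
\end{equation}

\begin{lemma}\label{lem-C2}
For every sufficiently large constant $A$ we have $\tr_\kappa\ho\leq Ce^{A(w-f_1)}$. On each compact subset of $U$ we have $C^{-1}\kappa\leq\ho\leq C\kappa$, and $w$ is uniformly bounded in every $C^k$ norm.
\end{lemma}

\begin{proof}
Since $\ddb\log(e^G+\eta)\geq\frac{e^G}{e^G+\eta}\ddb G\geq-C\kappa$, equation \eqref{eq:hat} gives $-\Ric(\ho)\geq-C\kappa$. Also $1/\tr_\kappa\ho\leq\tr_{\ho}\kappa$. Put $Q=\log\tr_\kappa\ho-A(w-f_1)$. For large $A$, Lemma \ref{lem-AY} gives
\[
\Delta_{\ho}Q\geq(A/2-C)\tr_{\ho}\kappa-An\geq\tr_{\ho}\kappa-An.
\]
For fixed $t$ and $\eta$ the function $|\sigma|^2\tr_\kappa\ho$ is bounded. So if $Ac>2$, then $Q\to-\infty$ along $B$ by \eqref{eq:barrier}. At a maximum point we have $\tr_{\ho}\kappa\leq An$, and hence
\[
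\tr_\kappa\ho\leq n(\tr_{\ho}\kappa)^{n-1}\,\ho^n/\kappa^n\leq C|\sigma|^{-2}.
\]
By \eqref{eq:barrier} again, $Q\leq C$. The local two-sided bound now follows from \eqref{eq:hat} and Lemma \ref{lem-C0}. The higher order bounds follow from the Evans-Krylov and Schauder estimates.
\end{proof}

\begin{lemma}\label{lem-eta}
For each $t$ we can choose $\eta\leq t^3$ such that $\int_Ue^w\mu\geq\int_Y\theta_\tau^n-t^2$.
\end{lemma}

\begin{proof}
Fix $t$. Along a sequence $\eta\to0$, the functions $\psi$ converge locally smoothly to a $\theta_\tau$-plurisubharmonic function $\psi_0$ with $(\theta_\tau+\ddb\psi_0)^n=e^{\psi_0+G}dV_B$ on $U$. By Lemma \ref{lem-C0}, $\psi_0\geq L_{\theta_\tau}-C_t$. The function $L_{\theta_\tau}$ has full Monge-Amp\`ere mass by \eqref{eq:stokes}. A less singular potential then also has full mass \cite[Proposition 1.6]{GZ}. Thus $\int_Ue^{\psi_0+G}dV_B=\int_Y\theta_\tau^n$. Since $e^w\mu=e^{\psi+G}dV_B$, Fatou's lemma concludes the proof.
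\end{proof}

From now on $\eta$ is chosen in this way.

\subsection*{One time step}
By the choice of $\Lambda$, the form $\beta_t=\theta+\ddb((1-t)\tau f-th)$ is \ka\ on $Y$. Apply Proposition \ref{prop-CY} with $\beta=\beta_t$, $\lambda=1/t$ and $F=(1-1/t)\xi_1$, and call the solution $\xi_2$. Put
\[
\om_t=\beta_t+\ddb(L+\xi_2),\qquad\chi=-G+\frac{\xi_2-\xi_1}t,\qquad v=w+t\chi.
\]
Then $v=(1-t)\tau f-th+L+\xi_2$, the metric $\om_t$ is complete, and
\begin{equation}\label{eq:step}
\om_t=\ho+t\ddb\chi=\theta+\ddb v,\qquad\om_t^n=e^\chi e^w\mu.
\end{equation}
Taking Ricci forms, we find
\begin{equation}\label{eq:ric}
\frac{\om_t-\ho}t=-\Ric(\om_t)-\ho+\theta'.
\end{equation}
This is one implicit time step of a twisted normalized \ka-Ricci flow starting at $\ho$.

Let $\lambda_1\leq\dots\leq\lambda_n$ be the eigenvalues of $\ho$ with respect to $\om_t$, and put
\[
\rho_t=\frac{\max(1-\lambda_1,0)}t\in[0,1/t].
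\]
By \eqref{eq:ric} we have $\Ric(\om_t)\geq((1-t)\ho-\om_t)/t$, and therefore
\begin{equation}\label{eq:ric2}
\Ric(\om_t)\geq-(1+\rho_t)\om_t.
\end{equation}

The classes of $\theta_\tau$ and $\beta_t$ differ from $[\theta]$ by combinations of exceptional divisors with coefficients $O(t)$. For an exceptional $B_i$ we have $[\theta]^{n-1}\cdot B_i=0$. So \eqref{eq:stokes} gives the basic identities
\begin{equation}\label{eq:mass}
\int_U\ho^k\wedge\om_t^{n-k}=V+O(t^2),\qquad0\leq k\leq n.
\end{equation}

\begin{lemma}\label{lem-vol}
We have $\chi\geq0$ and
\[
\int_U\chi\,e^w\mu+\int_U|\om_t^n-\ho^n|\leq Ct^2.
\]
\end{lemma}

\begin{proof}
Since $G\leq0$, the function $\chi$ is bounded below. At the points $z_l$ of Proposition \ref{prop-max} we have $\om_t\geq(1-o(1))\ho$. Hence $e^\chi e^w\mu\geq(1-o(1))e^w\mu$ there, by \eqref{eq:hat} and \eqref{eq:step}. Thus $\chi\geq0$.

Both $\om_t^n$ and $\ho^n$ therefore dominate $e^w\mu$. By \eqref{eq:mass} and Lemma \ref{lem-eta}, their total masses exceed that of $e^w\mu$ by at most $Ct^2$. The lemma follows, since $\chi\leq e^\chi-1$.
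\end{proof}

\begin{lemma}\label{lem-L2}
We have $\int_U\rho_t^2\,\om_t^n\leq C$.
\end{lemma}

\begin{proof}
Put $J=\lambda_1\cdots\lambda_n=\ho^n/\om_t^n$. We claim that pointwise
\begin{equation}\label{eq:amgm}
\tfrac12(t\rho_t)^2\leq\sum_k\lambda_k-n+(2n+1)|1-J|.
\end{equation}
If $J<1/2$, the right side is at least $1/2$, while $t\rho_t\leq1$. If $J\geq1/2$, then $-\log J\leq2|1-J|$, so the right side is at least $\sum_k(\lambda_k-1-\log\lambda_k)$. Each term of this sum is nonnegative, and $\lambda-1-\log\lambda\geq(1-\lambda)^2/2$ for $\lambda\leq1$. This proves \eqref{eq:amgm}.

Integrating against $\om_t^n$ gives
\[
\frac{t^2}2\int_U\rho_t^2\,\om_t^n\leq n\int_U(\ho-\om_t)\wedge\om_t^{n-1}+(2n+1)\int_U|\om_t^n-\ho^n|.
\]
The right side is at most $Ct^2$ by \eqref{eq:mass} and Lemma \ref{lem-vol}.
\end{proof}

It remains to show that the error disappears on compact sets.

\begin{lemma}\label{lem-loc}
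For small $t$, on each compact set $K\subset U$ we have
\[
C^{-1}\kappa\leq\om_t\leq C\kappa,\qquad\int_K|\om_t-\ho|_\kappa^2\,\kappa^n\leq Ct^3.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:ric}, $-\Ric(\om_t)\geq(\om_t-\ho)/t-C\kappa$. Fix a large $A$ for which Lemma \ref{lem-C2} holds, and put $Q=\log\tr_\kappa\om_t-A(v-f_1)$. Lemma \ref{lem-AY} gives
\[
\Delta_{\om_t}Q\geq\frac1t\Big(1-\frac{\tr_\kappa\ho}{\tr_\kappa\om_t}\Big)-An.
\]
Since $v\geq w$, we see as before that $Q\to-\infty$ along $B$. If $t\leq1/(2An)$, then $\tr_\kappa\om_t\leq2\tr_\kappa\ho$ at a maximum point. At that point
\[
Q\leq\log(2\tr_\kappa\ho)-A(w-f_1)\leq C
\]
by Lemma \ref{lem-C2}. The function $v$ is $\theta$-plurisubharmonic, and it is locally uniformly bounded in $L^1$ by Lemmas \ref{lem-C0} and \ref{lem-vol}. So it is locally uniformly bounded above, and $\om_t\leq C\kappa$ on $K$. The lower bound follows from $\om_t^n\geq e^w\mu$.

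Now take a fixed cutoff function $\zeta\in C_c^\infty(U)$ with $\zeta\geq0$ and $\zeta=1$ on $K$. On its support the eigenvalues $1/\lambda_k$ of $\om_t$ with respect to $\ho$ lie in a fixed compact subset of $(0,\infty)$. Therefore
\begin{align*}
C^{-1}|\om_t-\ho|_\kappa^2&\leq\tr_{\ho}\om_t-n-\log\frac{\om_t^n}{\ho^n}\\
&=t\Delta_{\ho}\chi-\chi+\log(1+\eta e^{-G})\leq t\Delta_{\ho}\chi+Ct^3.
\end{align*}
Multiply by $\zeta\ho^n$ and integrate by parts. Since $|\Delta_{\ho}\zeta|\,\ho^n\leq Ce^w\mu$, Lemma \ref{lem-vol} bounds the result by $Ct\int_U\chi e^w\mu+Ct^3\leq Ct^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{lem-C2}, along a sequence $t_j\to0$ the functions $w$ converge locally smoothly to a function $\varphi$. The form $\om=\theta+\ddb\varphi$ is \ka\ and satisfies $\om^n=e^\varphi\mu$. Hence $\Ric(\om)=-\om+\theta'\geq-\om$. By Fatou's lemma and \eqref{eq:stokes}, $\int_U\om^n\leq V$ and
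\begin{equation}\label{eq:degree}
\int_U\om\wedge\kappa^{n-1}\leq\int_Y\theta\wedge\kappa^{n-1}.
\end{equation}
By \eqref{eq:barrier}, the function $b=\varphi-f_1+C$ is proper and at least $1$, and $\Delta_\om b=n-\tr_\om(\theta+\ddb f_1)\leq n$. This proves (i).

Put $\om_j=\om_{t_j}$ and $\rho_j=\rho_{t_j}$. Then (ii) follows from Lemma \ref{lem-loc}. On compact sets $\rho_t\leq C|\om_t-\ho|_\kappa/t$, so $\int_K\rho_t^2\,\kappa^n\leq Ct$. Together with \eqref{eq:ric2} and Lemma \ref{lem-L2}, this proves (iii).
\end{proof}

\section{The heat flow on the universal cover}\label{sec4}

In this section we prove Theorem \ref{main} and its corollaries. Let $g$ and $g_j$ be the Riemannian metrics of $\om$ and $\om_j$, lifted to the universal cover $\tU$. Let $\Gamma$ be the deck group and put $N=2n$. We now write $\Delta$ for the Laplace-Beltrami operator of $g$, so that $\Delta b\leq N$. We write $P_s$ and $P^j_s$ for the minimal heat semigroups of $g$ and $g_j$ on $\tU$.

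For a function or a tensor $u$ on $\tU$, define a function on $U$ by
\[
\|u\|(z)=\Big(\sum_{\tilde z\mapsto z}|u(\tilde z)|^2\Big)^{1/2}.
\]
If $u_0\in C_c^\infty(\tU)$, then $(P_su_0)^2\leq P_s(u_0^2)$. Summing over $\Gamma$ gives
\begin{equation}\label{eq:l2}
\|P_su_0\|\leq\sup\|u_0\|,\qquad\text{and likewise}\qquad\|P^j_su_0\|\leq\sup\|u_0\|.
\end{equation}

We will use the following observation twice. Let $u$ solve the heat equation of $g$ on $\tU\times[0,S]$, with smooth compactly supported initial data and with $\|u\|$ bounded. Over a compact set $K\subset U$ the function $u$ is square integrable, and $\Gamma$ acts cocompactly there. By interior parabolic estimates,
\begin{equation}\label{eq:decay}
\text{$u$ and its derivatives tend to $0$ at infinity over $K$, uniformly in $s\in[0,S]$.}
\end{equation}

\begin{proposition}\label{prop-grad}
For $u_0\in C_c^\infty(\tU)$ there is a constant $C(u_0)$ such that $|\nabla P_Su_0|\leq C(u_0)e^S$ on $\tU$ for all $S>0$.
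\end{proposition}

\begin{proof}
Put $u_j=P^j_su_0$. Norms, gradients and integrals involving $u_j$ are taken with respect to $g_j$. Constants may depend on $u_0$, but not on $j$ or on the parameter $R$ below. We have
\begin{equation}\label{eq:energy}
\int_{\tU}|\nabla u_j(s)|^2\leq\int_{\tU}|\nabla u_0|^2\leq C.
\end{equation}

\emph{Convergence.} Since $\om_j$ is \ka, the Laplacian of $u_0$ for $g_j$ is $2\tr_{\om_j}\ddb u_0$, which is uniformly bounded by (ii). So $\partial_su_j$ is uniformly bounded. A subsequence of $u_j$ therefore converges in $C([0,S];L^2_{\rm loc})$ to a function $u$, and the differentials converge weakly in $L^2_{\rm loc}$ at each time. By (ii), $u$ solves the heat equation of $g$ with initial value $u_0$. It is smooth, and $\|u\|$ is bounded by \eqref{eq:l2}.

For $\epsilon>0$ consider the functions $\pm(u-P_su_0)-\epsilon(b+(N+1)s)$. They are strict subsolutions of the heat equation and are negative at $s=0$. A positive supremum on $\tU\times[0,S]$ would be attained, by \eqref{eq:decay} and the properness of $b$, which is impossible. Hence $u=P_su_0$.

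\emph{Energy near the boundary.} Put $\zeta=\min\{1,\max\{2-b/R,0\}\}$, where $R$ is so large that $\zeta=1$ on the support of $u_0$. On $(U,g)$ we have
\[
\int_{\{b<2R\}}|\nabla b|^2=\int_{\{b<2R\}}(2R-b)\Delta b\leq2RN\operatorname{Vol}(U),
\]
so $\int_U|\nabla\zeta|^2\leq C/R$. Since $\zeta$ has compact support in $U$, the same bound holds for $g_j$ when $j$ is large. On the complete manifold $(\tU,g_j)$, integration by parts gives
\[
\frac d{ds}\int_{\tU}(1-\zeta)^2u_j^2\leq-\int_{\tU}(1-\zeta)^2|\nabla u_j|^2+4\int_U\|u_j\|^2|\nabla\zeta|^2.
\]
Integrating in time and using \eqref{eq:l2}, we obtain
\begin{equation}\label{eq:tight}
\limsup_{j\to\infty}\int_0^S\int_{\{b\geq2R\}}\|\nabla u_j\|^2\leq\frac{CS}R,
\end{equation}
where the inner integral is over a subset of $U$.

\emph{The Bochner formula.} By (iii), $(\partial_s-\Delta_{g_j})|\nabla u_j|\leq(1+\rho_j)|\nabla u_j|$ in the weak sense. The metric $g_j$ is complete with Ricci curvature bounded below. So $|\nabla u_j|$ is bounded on $\tU\times[0,S]$, and the maximum principle gives
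\[
e^{-S}|\nabla u_j(S)|\leq\sup|\nabla u_0|+\int_0^SP^j_{S-s}\big(\rho_j|\nabla u_j(s)|\big)\,ds.
\]
Multiply by a nonnegative $k\in C_c^\infty(\tU)$ and integrate. We use the symmetry of $P^j_s$, the Cauchy-Schwarz inequality on each fibre of $\tU\to U$, and \eqref{eq:l2} for $k$. This gives
\begin{equation}\label{eq:duhamel}
e^{-S}\int_{\tU}k|\nabla u_j(S)|\leq C(u_0)\int_{\tU}k+\sup\|k\|\int_0^S\int_U\rho_j\|\nabla u_j\|.
\end{equation}
Split the last integral at $b=2R$. The part over $\{b\leq2R\}$ tends to zero by \eqref{eq:energy}, since $\rho_j\to0$ in $L^2_{\rm loc}$. The remaining part has upper limit at most $CSR^{-1/2}$, by \eqref{eq:tight} and the $L^2$ bound on $\rho_j$. As $R$ is arbitrary, the last term of \eqref{eq:duhamel} tends to zero.

By (ii) and weak lower semicontinuity, $e^{-S}\int k|\nabla u(S)|\leq C(u_0)\int k$ with respect to $g$. Since $k$ is arbitrary, the proposition follows.
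\end{proof}

Once the gradient is known to be bounded, the argument of Li and Yau \cite{LY} can be run on the incomplete manifold $(\tU,g)$, using $\log b$ as a barrier.

\begin{proposition}\label{prop-harnack}
The minimal heat kernel $\tilde p_s$ of $(\tU,g)$ satisfies, for $0<s<s'$,
\begin{equation}\label{eq:harnack}
\tilde p_s(x,y)\leq\tilde p_{s'}(x,y')\Big(\frac{s'}s\Big)^N\exp\Big(\frac{d(y,y')^2}{2(s'-s)}+N(s'-s)\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $0\leq u_0\in C_c^\infty(\tU)$ and $a>0$. Put
\[
\ell=\log(P_su_0+a),\qquad e=|\nabla\ell|^2,\qquad F=s(e-2\partial_s\ell).
\]
By Proposition \ref{prop-grad} and the identity $\partial_sP_su_0=P_s\Delta u_0$, both $e$ and $F$ are bounded on $\tU\times[0,S]$. Since $\Ric(g)\geq-g$, the pointwise computation of \cite[Lemma 1.1]{LY} gives
\begin{align*}
(\Delta-\partial_s)F&\geq-2\langle\nabla\ell,\nabla F\rangle+\frac s{2N}\Big(e+\frac Fs\Big)^2-\frac Fs-2se\\
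&\geq-2\langle\nabla\ell,\nabla F\rangle+\frac{F^2}{2Ns}-\frac Fs-2Ns,
\end{align*}
where the second inequality holds wherever $F\geq0$.

Suppose that $F-\epsilon\log b$ has a positive supremum on $\tU\times[0,S]$. By \eqref{eq:decay} and the properness of $b$, it is attained, at a time $s>0$. At that point $\nabla F=\epsilon\nabla\log b$ and $(\Delta-\partial_s)F\leq\epsilon\Delta\log b$. Since $\Delta\log b\leq N-|\nabla\log b|^2$, we obtain
\[
\frac{F^2}{2Ns}-\frac Fs-2Ns\leq\epsilon\big(\Delta\log b+2|\nabla\ell||\nabla\log b|\big)\leq\epsilon(N+e).
\]
Letting $\epsilon\to0$ shows that $F\leq2N(1+S)$ on $\tU\times[0,S]$. As $S$ is arbitrary,
\[
\partial_s\ell\geq\tfrac12|\nabla\ell|^2-N(1/s+1).
\]
Integrate this along a constant speed path from $(y,s)$ to $(y',s')$ whose length is close to $d(y,y')$. Then let $a\to0$, and let $u_0$ tend to the Dirac mass at $x$.
\end{proof}

For $x\in\tU$ put $A_R=\{\gamma\in\Gamma:d(x,\gamma x)\leq R\}$.

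\begin{proposition}\label{prop-double}
There are constants $R\geq1$ and $M$, depending only on $n$, such that $A_{2R}$ is finite and $|A_{2R}|\leq M|A_R|$ for every $x\in\tU$.
\end{proposition}

\begin{proof}
Here $C$ depends only on $n$. Put $q_s(\gamma)=\tilde p_s(x,\gamma x)$ and $m_s=\sum_\gamma q_s(\gamma)$. The sum $m_s$ is the diagonal value of the minimal heat kernel of $(U,g)$ at the image of $x$. So it is finite and nonincreasing in $s$. Let $I=m_1/q_1(1)$.

For $r\geq1$ and $\gamma\in A_r$, inequality \eqref{eq:harnack} with $s=1$ and $s'=1+r$ gives $q_1(1)\leq e^{Cr}q_{1+r}(\gamma)$. Summing over $A_r$, we get
\begin{equation}\label{eq:upper}
|A_r|\leq e^{Cr}I.
\end{equation}
Inequality \eqref{eq:harnack} and the monotonicity of $q_s(1)$ also give $q_s(1)\leq Cs^{-N}q_1(1)$ for $0<s<2$. The diagonal heat kernel takes the same values at $x$ and at $\gamma x$. So Proposition \ref{prop-gauss} yields
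\[
q_1(\gamma)\leq Cq_1(1)e^{-d(x,\gamma x)^2/5}.
\]
Combining this with \eqref{eq:upper}, for an integer $R\geq1$ we have
\[
\sum_{\gamma\notin A_R}q_1(\gamma)\leq Cm_1\sum_{r\geq R}e^{C(r+1)-r^2/5}.
\]
This is at most $m_1/2$ for a suitable $R=R(n)$. On the other hand $q_1(\gamma)\leq q_1(1)$, by the semigroup property and the Cauchy-Schwarz inequality. Hence $|A_R|\geq I/2$, and \eqref{eq:upper} gives $|A_{2R}|\leq2e^{2CR}|A_R|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\theta$ and $\kappa$ as in Section \ref{sec3}. Since $-(K_X+D)$ is nef, that section applies to $\delta\om_X$ for every $\delta>0$, with $\delta\theta$ and $\delta\kappa$ in place of $\theta$ and $\kappa$. Call the resulting metric $\om^\delta$. By \eqref{eq:degree},
\begin{equation}\label{eq:small}
\int_U\tr_\kappa\om^\delta\;\kappa^n\leq C\delta,
\end{equation}
where from now on $C$ is independent of $\delta$.

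We find short generators by the averaging argument of \cite{DPS,Pa}. Choose finitely many smooth loops $l_i:[0,1]\to U$ at a point $x_0$ that generate $\pi_1(U,x_0)$. Choose $\kappa$-orthonormal frames $E_i(r)$ along $l_i$ which all start and end at the same frame at $x_0$. For $y$ in a small ball of $\mathbb R^N$, put
\[
l_{i,y}(r)=\exp^\kappa_{l_i(r)}\big(E_i(r)y\big).
\]
For each $y$ these loops have a common base point and generate the fundamental group. For each $r$ the map $y\mapsto l_{i,y}(r)$ is a diffeomorphism onto a subset of a fixed compact set, with Jacobian bounded below. By Fubini's theorem, the Cauchy-Schwarz inequality and \eqref{eq:small},
\[
\int\operatorname{Length}_{\om^\delta}(l_{i,y})\,dy\leq C\int_U(\tr_\kappa\om^\delta)^{1/2}\kappa^n\leq C\sqrt\delta.
\]
So there are a point $x\in\tU$ and a finite symmetric generating set $S\ni1$ of $\Gamma$ contained in $A_{C\sqrt\delta}$, where distances are taken for $\om^\delta$.

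Let $R$ and $M$ be as in Proposition \ref{prop-double}, and let $M'$ be as in Proposition \ref{prop-BGT}. These numbers depend only on $n$. Choose $\delta$ with $M'C\sqrt\delta\leq R$. Then $S^{M'}\subset A_R$ and $|A_R\cdot A_R|\leq|A_{2R}|\leq M|A_R|$. Proposition \ref{prop-BGT} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-klt}]
We first prove the second assertion. Suppose $\pi_1(X_{\reg})$ is infinite. It is finitely generated and virtually nilpotent, so a subgroup of finite index surjects onto $\mathbb Z$. The corresponding cover of $X_{\reg}$ extends to a quasi-\'etale cover $X'\to X$. The variety $X'$ is klt, and $b_1(X'_{\reg})>0$.

Write $X'_{\reg}=Y'\setminus E$, where $Y'$ is a log resolution with exceptional divisor $E$. The components of $E$ are linearly independent in $H^2(Y',\mathbb Q)$ by the negativity lemma. So the Gysin sequence gives $b_1(X'_{\reg})=b_1(Y')$. Since klt singularities are rational, this number equals $2h^1(X',\mathcal O_{X'})$. Thus $H^1(X',\mathcal O_{X'})\neq0$, which proves the second assertion.

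In general, $X$ has a quasi-\'etale cover $T\times Z$, where $T$ is an abelian variety and $Z$ is a klt variety with $K_Z\equiv0$ satisfying the hypothesis of the second assertion. This is Kawamata's theorem \cite[Corollary 3.6]{GKP}, applied to the index one cover of $X$. So $\pi_1(X_{\reg})$ contains $\pi_1(T)\times\pi_1(Z_{\reg})$ with finite index, and the second factor is finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-qp}]
By Gongyo \cite{Go}, the pair $(Y,B)$ has a log minimal model. That is, there is a birational contraction $\phi:Y\dashrightarrow X$ such that, with $D=\phi_*B$, the pair $(X,D)$ is dlt and $K_X+D$ is nef. It has numerical dimension zero, so $K_X+D\equiv0$.

The map $\phi^{-1}$ is an open embedding outside a closed subset $W\subset X$ of codimension at least two. It identifies $X_{\reg}\setminus(D\cup W)$ with a Zariski open subset of $Y\setminus B$. Removing $W$ does not change $\pi_1(X_{\reg}\setminus D)$. Hence this group surjects onto $\pi_1(Y\setminus B)$, and Theorem \ref{main} applies.
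\end{proof}

\section{Further discussions}

The conjecture of Gachet, Liu and Moraga \cite{GLM} is stronger than Theorem \ref{main} in two respects. First, it allows fractional coefficients in $D$ and concerns the orbifold fundamental group. Along a fractional component the completion of Section \ref{sec3} would change the intersection numbers by order $t$, and Lemma \ref{lem-L2} would fail. Such components should be kept as cone singularities of the metrics $\om_t$.\\

Second, the conjecture asks for a solvable subgroup of rank at most $2n$ whose index is bounded in terms of $n$. Our argument leaves the finite subgroup $H$ uncontrolled. A version of the Margulis lemma of Kapovitch-Wilking \cite{KW} for the metrics of Theorem \ref{main2} would address this.\\

Finally, the $L^2$ bound of Lemma \ref{lem-L2} uses only that the singular set has codimension at least two. Gradient bounds like Proposition \ref{prop-grad} are the main hypothesis in the approach of \cite{Sz} to the RCD property of singular \ka-Einstein metrics. We expect that simultaneous completion can supply them for Einstein constants of every sign.

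\end{document}
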